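\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,amscd}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{eg}[thm]{Example}
\newtheorem{defn}[thm]{Definition}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\KMW}{K^{MW}}
\newcommand{\al}{\alpha}
\DeclareMathOperator*{\colim}{colim}

\begin{document}
\title{The unstable $\eta$-inverted motivic spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{14F42, 55Q40, 55Q25}
\keywords{motivic homotopy theory, unstable homotopy group,
$\eta$-inverted homotopy group, EHP sequence}

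\begin{abstract}
We calculate all of the higher unstable homotopy groups of the motivic spheres
$\A^n\setminus 0$ and $(\bP^1)^{\wedge n}$ after inverting $\eta$ and
localizing at $2$, over any field of characteristic zero. First we resolve the
$\Gm$-loop space of $\A^n\setminus 0$ by spheres. Then we carry out an EHP
induction. The outcome is that each sphere has either two or four shifted
copies of the $\eta$-inverted stable stems. We also show that the
$\eta$-inverted homotopy groups of $SL_n$ vanish for odd $n$, and that these
answers are valid without inverting $\eta$ in an explicit range of weights.
\end{abstract}

\maketitle

\section{Introduction}

Inverting the Hopf map $\eta$ isolates a part of motivic stable homotopy theory
that can be computed in every degree. Andrews and Miller \cite{AM} determined
this part over $\C$. Guillou and Isaksen \cite{GI} determined it over $\R$,
found groups of the same orders as the classical image of $J$, and raised the
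question of other fields. After work of Wilson \cite{Wi} and of Ormsby and
R\"ondigs \cite{OR}, Bachmann and Hopkins \cite{BH1} gave the answer over every
field $F$ of characteristic not $2$. Let $W$ be the $2$-localized Witt ring of
$F$. Then the $2$-local $\eta$-inverted Milnor-Witt $s$-stem is
\begin{equation}\label{eq:stable}
\Pi_s=\begin{cases}
W & s=0,\\
W/8k & s=4k-1>0,\\
\ker(8k\colon W\to W) & s=4k>0,\\
0 & \text{otherwise.}
\end{cases}
\end{equation}

This article solves the corresponding unstable problem for the spheres
$\A^n\setminus 0$ and $(\bP^1)^{\wedge n}$. The unstable homotopy sheaves of
$\A^n\setminus 0$ carry the obstructions to splitting vector bundles on smooth
affine varieties, and explicit calculations of them have been confined to the
first few stems. Morel \cite{Mo} computed the lowest sheaf. The next one was
analyzed by Asok and Fasel \cite{AF1,AF2} for $n=2,3$, and by Asok, Bachmann,
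and Hopkins \cite{ABH} in general. See \cite{AF3,AWW,LY} for related
calculations for other spheres and for $SL_n$. The sheaves in \cite{AF1,AF2}
contain contributions from powers of the fundamental ideal that support
infinitely many multiplications by $\eta$ but vanish stably. We will see that
these are the beginning of a second copy of $\Pi_*$.

Our tool is a pair of EHP sequences. The sequence for simplicial suspension is
due to Wickelgren and Williams \cite{WW}. For suspension by $\Gm$, we study the
$\Gm$-loop space $L_n$ of $\A^{n+1}\setminus 0$. Bachmann's affine Grassmannian
model \cite{Ba} leads to a cell structure on $L_n$, and norms along finite flat
maps provide Hopf invariants. With these, we resolve $L_n$ by fiber sequences
whose bases are the spheres $(\bP^1)^{\wedge 2^jn}$.

The error terms in both sequences are then built from spheres of the same two
kinds in lower stems. This makes an induction possible. The induction needs to
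know that certain elements of $W$ are units. They all lie in degrees where
complex realization detects units, so the question reduces to classical Hopf
invariants.

To state the results, let $S^{a+b\al}$ be $S^a\wedge\Gm^{\wedge b}$. For a
pointed motivic space $X$ over $F$ and $a\geq 2$, put
\[
\pi_{a+b\al}X=[S^{a+b\al},X]\otimes\Z_{(2)},\qquad
\varpi_aX=\colim_b\,\pi_{a+b\al}X,
\]
where the colimit is formed by precomposing with $\eta$. The maps here are
unstable maps.

\begin{thm}\label{thm:spheres}
Let $F$ have characteristic zero, and let $a\geq2$.
\begin{enumerate}
\item If $n\geq 2$ is even, then
$\varpi_a(\A^n\setminus0)\cong\Pi_{a-n+1}\oplus\Pi_{a-2n+2}$.
\item If $n\geq 3$ is odd, then
$\varpi_a(\A^n\setminus0)\cong\Pi_{a-n+1}\oplus\Pi_{a-2n+3}$.
\item If $n\geq 2$ is even, then
$\varpi_a(\bP^1)^{\wedge n}\cong
\Pi_{a-n}\oplus\Pi_{a-2n+1}\oplus\Pi_{a-2n+1}\oplus\Pi_{a-4n+2}$.
\item If $n\geq1$ is odd, then
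$\varpi_a(\bP^1)^{\wedge n}\cong\Pi_{a-n}\oplus\Pi_{a-4n+2}$.
\end{enumerate}
In each case, stabilization is the projection to the first summand.
\end{thm}

In particular, every $\eta$-inverted stable class desuspends to
$\A^2\setminus0$. The two families of classes cancel in pairs in the special
linear groups.

\begin{thm}\label{thm:SL}
Let $F$ have characteristic zero, and let $a\geq2$. If $n$ is odd, then
$\varpi_aSL_n=0$. If $n$ is even, then the projection $SL_n\to\A^n\setminus0$
is an isomorphism on $\varpi_a$.
\end{thm}

In each degree $a$, these theorems determine the groups $\pi_{a+b\al}$
themselves for all but finitely many $b$.

\begin{thm}\label{thm:range}
Let $X$ be any of the spaces in Theorems \ref{thm:spheres} and \ref{thm:SL}.
Then $\pi_{a+b\al}X\to\varpi_aX$ is an isomorphism when $a\geq 2$ and
$b\geq 2a+6$.
\end{thm}

In view of the resemblance between $\Pi_*$ and the image of $J$, Theorem
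\ref{thm:spheres} is a motivic counterpart of Mahowald's theorem on the image
of $J$ in the EHP sequence \cite{Ma}. The shape of the answers was suggested by
the Goodwillie towers of spheres \cite{ArM} and by the $\eta$-towers in the
unstable Novikov spectral sequence \cite{BD}, although neither appears in the
proofs. Bachmann and Hopkins \cite{BH2} have already used affine Grassmannians
to compute the motivic homology of $\Gm$-loop spaces of spheres, and they
construct motivic versions of Toda's fibrations. Sections \ref{sec:loops} and
\ref{sec:EHP} are related to that work. We need cell structures and fiber
sequences for $L_n$ itself, over fields that may be formally real.

If $-1$ is a sum of squares in $F$, then the Witt ring is $2$-primary torsion,
so Theorems \ref{thm:spheres} and \ref{thm:SL} hold without localizing at $2$.
We do not treat odd primes over formally real fields, fields of positive
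characteristic, or the remaining spheres $S^{a+b\al}$.

\section{Preliminaries}

\subsection{Notation}
All spaces, fiber sequences, and named homotopy classes are constructed over
$\Q$ and then extended to a fixed field $F$ of characteristic zero. This base
change is essentially smooth, so it preserves fiber sequences and loop spaces.
\begin{enumerate}
\item $A_n=\A^n\setminus0\simeq S^{n-1+n\al}$, and
$T^n=\A^n/A_n\simeq(\bP^1)^{\wedge n}\simeq S^{n+n\al}$.
\item $\iota$ is the identity map of a sphere.
\item $\Omega$ and $\Omega^\al$ are the simplicial and $\Gm$-loop functors.
\item $L_n=\Omega^\al A_{n+1}$. Note that $\varpi_aL_n=\varpi_aA_{n+1}$.
\item $QX=\colim_k\Omega^{k+k\al}(T^k\wedge X)$.
\item $\Sigma^\infty$ is stabilization with respect to $S^1$ only.
\item $|X|$ is the complex realization of $X$.
\item $\KMW_*$ is the $2$-localized Milnor-Witt $K$-theory of the base field.
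\end{enumerate}

\subsection{Grading conventions}
An element of $\varpi_aX$ has \emph{degree} $a$. If $X=S^{d+q\al}$, then it
has \emph{stem} $a-d$, and it stabilizes to an element of $\Pi_{a-d}$. We use
one name for an element of $\pi_{a+b\al}X$ and for its image in $\varpi_aX$.
Permuting the smash factors of a source sphere acts on $\varpi_a$ by $\pm1$.
Such signs never matter, and we suppress them.

\subsection{Standard facts}
\begin{enumerate}
\item[(F1)] \cite[Chapter 6]{Mo} The sphere $S^{a+b\al}$ is $(a-1)$-connected,
and $\Omega^\al$ preserves connectivity. For $a\geq2$ and $b\geq1$ we have
$\pi_{a+c\al}S^{a+b\al}=\KMW_{b-c}$, compatibly with suspension. Here $\KMW_0$
is the Grothendieck-Witt ring and $\KMW_{-r}=W\eta^r$ for $r>0$. Hence
$\varpi_aX$ is a $W$-module.
\item[(F2)] \cite[Chapter 6]{Mo} Let $f$ be a map of simply connected motivic
spaces. Suppose that the cofiber of $\Sigma^\infty f$ is $r$-connective, i.e.,
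that its homotopy sheaves vanish below degree $r$. Then the relative homotopy
sheaves of $f$ vanish below degree $r$ and agree with those of the cofiber in
degree $r$.
\item[(F3)] \cite[Section 4.3]{AFH} Simply connected motivic spaces have a
$2$-localization, which tensors their homotopy sheaves with $\Z_{(2)}$.
\item[(F4)] \cite{Mo,AF3} We have $SL_n/SL_{n-1}\simeq A_n$ and
$SL_n\simeq\Omega BSL_n$. There are fiber sequences
$SL_l/SL_k\to SL_m/SL_k\to SL_m/SL_l$ and $\Gm\to A_2\to\bP^1$.
\item[(F5)] For a fiber sequence $\Phi\to Z\to\Sigma A$, there is an
equivalence $Z/\Phi\simeq\Sigma A\wedge\Phi_+$. Indeed, colimits of motivic
spaces are universal, so $Z$ is a pushout of
$\Phi\leftarrow A\times\Phi\to\Phi$.
\end{enumerate}

Simply connected spaces and spectra, whether motivic or classical, are
implicitly localized at $2$. The exceptions are Lemma \ref{lem:Gr} and
Proposition \ref{prop:Hopf}, whose proofs are integral.

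\begin{lemma}\label{lem:unit}
Let $1\leq r\leq3$. Over $\Q$, an element of $\KMW_{-r}$ is a unit multiple of
$\eta^r$ if its complex realization is stably non-zero.
\end{lemma}

\begin{proof}
The $2$-local Grothendieck-Witt and Witt rings are local, and their units are
the elements of odd rank. The realization of $c\eta^r$ is
$\operatorname{rank}(c)\eta^r$, and $2\eta=0$ classically.
\end{proof}

\begin{lemma}\label{lem:Betti}
Complex realization preserves fiber sequences with connected base.
\end{lemma}

\begin{proof}
If $\Phi\to Z\to B$ is such a sequence, then $B$ is the bar construction of
$\Omega B$, and $Z$ is the bar construction for the action of $\Omega B$ on
$\Phi$. Realization preserves colimits and finite products, so it preserves
groups, actions, and bar constructions.
\end{proof}

\section{The $\Gm$-loop space of a sphere}\label{sec:loops}

Call an $S^1$-spectrum $X$ over $\Q$ \emph{even} if it is the colimit of a
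sequence $0=X^{-1}\to X^0\to X^1\to\cdots$ in which $X^j/X^{j-1}$ is a finite
wedge of copies of $T^j$. These cells give a basis for the homology of $|X|$.

\begin{lemma}\label{lem:even}
Let $f\colon X\to Y$ be a map of $2$-local even spectra such that $|f|$ is
injective in mod $2$ homology. Then the cofiber of $f$ is even. If $|f|$ is an
equivalence, then so is $f$.
\end{lemma}

\begin{proof}
The spectrum $Y/Y^j$ is $(j+1)$-connective, so $[X^j,Y/Y^j]$ and
$[\Sigma X^j,Y/Y^{j+1}]$ vanish. Thus $f$ refines to a filtered map. On the
$j$th quotients it is a matrix over the local ring $\KMW_0$, or over $\Z_{(2)}$
if $j=0$. This matrix is injective modulo the maximal ideal, so it is split
injective with free cokernel. For the last claim, an even spectrum with
contractible realization has no cells.
\end{proof}

\begin{lemma}\label{lem:Gr}
Let $G_n=\Omega^\al SL_n$. Then $\Sigma^\infty_+G_n$ is even, and the natural
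map $|G_n|\to\Omega SU(n)$ is an equivalence.
\end{lemma}

\begin{proof}
By \cite[Theorem 20]{Ba}, $G_n$ is equivalent to the affine Grassmannian of
$SL_n$. We recall its Birkhoff decomposition; see \cite{Fa} and
\cite[Chapter 7]{Ku}. For a cocharacter $\lambda$ of the diagonal torus, let
$\ell(\lambda)$ be the dimension of the Iwahori orbit of $t^\lambda$, and let
$C_\lambda$ be the orbit of $t^\lambda$ under the opposite Iwahori subgroup of
$SL_n[t^{-1}]$. The $C_\lambda$ partition the Grassmannian, and each is
$\A^1$-contractible. The union $V_j$ of those with $\ell(\lambda)\leq j$ is
open. The translate $O_\lambda$ of the big cell by $t^\lambda$ is an open
neighborhood of $C_\lambda$ contained in $C_\lambda\cup V_{\ell(\lambda)-1}$,
and
\[
(O_\lambda,C_\lambda)\cong
(\A^{\ell(\lambda)}\times C_\lambda,\,0\times C_\lambda).
\]
Zariski excision now gives
\[
V_j/V_{j-1}\simeq\bigvee_{\ell(\lambda)=j}O_\lambda/(O_\lambda\setminus C_\lambda)
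\simeq\bigvee_{\ell(\lambda)=j}T^j.
\]
A map from a quasi-compact scheme to the Grassmannian lands in some $V_j$. This
proves the first claim.

By Bott's calculation \cite{Bo}, the number of $\lambda$ with $\ell(\lambda)=j$
is the rank of $H_{2j}\Omega SU(n)$, and the ring $H_*\Omega SU(n)$ is
polynomial on the reduced homology of $\C P^{n-1}$. Let $p$ range over the
variety of rank one projectors, with base point $p_0$. The loops
$t\mapsto(1-p+tp)(1-p_0+t^{-1}p_0)$ lift Bott's map
$\C P^{n-1}\to\Omega SU(n)$ to $|G_n|$. So $|G_n|\to\Omega SU(n)$ is a map of
connected $H$-spaces that is onto in integral homology. The homology groups on
both sides are free of the same finite ranks, so it is an equivalence.
\end{proof}

\begin{prop}\label{prop:cells}
For $n\geq1$, the natural map $|L_n|\to\Omega S^{2n+1}$ is an equivalence. For
$n\geq2$, the space $L_n$ is the colimit of a sequence
\[
T^n=L_n^{[1]}\to L_n^{[2]}\to L_n^{[3]}\to\cdots,
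\]
where $T^n\to L_n$ is the unit map and $L_n^{[k]}$ is the cofiber of a map
$A_{kn}\to L_n^{[k-1]}$.
\end{prop}

\begin{proof}
Apply $\Omega^\al$ to the principal fibration $SL_n\to SL_{n+1}\to A_{n+1}$.
Since $L_n$ is connected, it is the space of homotopy orbits of $G_n$ acting on
$G_{n+1}$. The first claim follows from Lemma \ref{lem:Gr}.

Let $\Lambda=\Sigma^\infty_+G_n$ and $M_0=\Sigma^\infty_+G_{n+1}$, so that
$\Sigma^\infty_+L_n=M_0\wedge_\Lambda S^0$. We construct $\Lambda$-modules
$M_k$ that are even as spectra, with $H_*|M_k|$ free over $H_*|\Lambda|$ on one
generator in each degree $2in$ for $i\geq k$. The module $M_0$ has this form by
Lemma \ref{lem:Gr}. The bottom cell of $M_k$ extends to a module map
$T^{kn}\wedge\Lambda\to M_k$. Its cofiber $M_{k+1}$ has the required form by
Lemma \ref{lem:even}. We obtain cofiber sequences
\[
T^{kn}\to M_k\wedge_\Lambda S^0\to M_{k+1}\wedge_\Lambda S^0
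\]
whose middle terms are $kn$-connective. Hence $\Sigma^\infty L_n$ is even, with
one cell $T^{kn}$ for each $k\geq1$.

By Lemma \ref{lem:even}, the stable cofiber of $T^n\to L_n$ is even, with cells
$T^{in}$ for $i\geq2$. Suppose that the stable cofiber of $L_n^{[k-1]}\to L_n$
is even, with cells $T^{in}$ for $i\geq k$. By (F2), its bottom cell lifts to
$\pi_{kn+kn\al}(L_n,L_n^{[k-1]})$. Attaching a cell along this class produces
$L_n^{[k]}\to L_n$ and removes the bottom cell from the stable cofiber. By (F2)
again, the colimit is $L_n$.
\end{proof}

\section{Motivic Hopf invariants}

Next we construct James-Hopf invariants on $L_n$. The construction imitates the
description of the classical invariants by multiple points \cite{KS}, with the
Hilbert scheme of the line in place of a configuration space.

We use the following part of \cite[Theorem 3.3 and Corollary 3.11]{BHo}. A
finite locally free map $p\colon D\to B$ induces a symmetric monoidal functor
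$p_\otimes$ from pointed motivic spaces over $D$ to those over $B$. It
preserves sifted colimits, and it takes $U_+$ to $(p_*U)_+$, where $p_*$ is
Weil restriction. If $Z\subset U$ is closed, then it takes $U/(U\setminus Z)$
to the quotient of $p_*U$ by the open set of sections that do not land
set-theoretically in $Z$.

\begin{prop}\label{prop:Hopf}
For $n\geq1$ and $k\geq1$, there is a map $e_k\colon L_n\to QT^{kn}$ such that
the associated stable map $\Omega S^{2n+1}\to S^{2kn}$ is an isomorphism on
$H_{2kn}$. The map $e_1$ is stabilization.
\end{prop}

\begin{proof}
Let $B\cong\A^k$ be the space of monic polynomials $f(z)$ of degree $k$, with
origin $z^k$. Let $p\colon D\to B$ be the universal zero scheme. For a pointed
space $X$ over $\Q$, write $N(X)=p_\otimes(X_D)$. Constant sections give a
natural map $X_B\to N(X)$.

Put $d=k(n+1)$. The basis $1,z,\dots,z^{k-1}$ of $\mathcal{O}[z]/f$ identifies
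$p_*\A^{n+1}$ with $V=B\times\A^d$. Thus $N(T^{n+1})=V/(V\setminus Z)$, where
$Z$ consists of the $(n+1)$-tuples of nilpotent elements. The element $z$ is
nilpotent modulo $f$ only when $f=z^k$, so it defines a map
$B/(B\setminus0)\to N(T^1)$ over $B$.

Let $X=L_n$, and let $g\colon X\wedge T^1\to T^{n+1}$ be the suspension of the
counit. Form the composite
\begin{equation}\label{eq:norm}
X_B\wedge B/(B\setminus0)\to N(X)\wedge N(T^1)
\xrightarrow{N(g)}V/(V\setminus Z).
\end{equation}
Since $Z$ contains the zero section, the projection $V\to\A^d$ induces a map
$V/(V\setminus Z)\to T^d$. Forgetting the base $B$, we get a map
$X\wedge T^k\to T^d$. Its adjoint defines $e_k$.

Now pull \eqref{eq:norm} back along the map $B'=\A^k\to B$ that takes
$(z_1,\dots,z_k)$ to $\prod(z-z_i)$, and forget the base. This gives
\[
g'\colon X\wedge T^k\to V'/(V'\setminus Z').
\]
There are two maps from the target to $T^d$. The first is the projection. Its
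composite with $g'$ is $e_k$, precomposed with a self-map of $T^k$ whose
realization has degree $k!$.

The second is evaluation at $z_1,\dots,z_k$. Evaluation is a natural monoidal
transformation from the pullback of $N(Y)$ to $(Y^{\wedge k})_{B'}$. Indeed, it
is defined and natural for $Y=U_+$ with $U$ smooth and affine, and it extends
by sifted colimits. So its composite with $g'$ is $g^{\wedge k}$, precomposed
with the diagonal of $X$.

We claim that the two maps pull the fundamental class of $T^d$ back to the same
element of
\[
\widetilde H^{2d,d}(V'/(V'\setminus Z');\Z)=CH_k(Z').
\]
Stratify $B'$ by the pattern of equalities among the $z_i$. A stratum with $j$
distinct roots is open in $\A^j$. Over it, $Z'$ is a vector bundle of rank
$(k-j)(n+1)$, so this part of $Z'$ has dimension $k+(k-j)n$ and has no Chow
groups in lower dimensions. The strata with $j<k$ therefore contribute nothing
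to $CH_k$, and the claim can be checked where the roots are distinct. There
evaluation is a linear isomorphism, and both classes are the class of the zero
section.

Let $x_k\in H^{2kn}(\Omega S^{2n+1};\Z)$ be the class defined by $|e_k|$.
Passing to singular cohomology, we have shown that $k!\,x_k=x_1^k$. The
cohomology of $\Omega S^{2n+1}$ is a divided power algebra on $x_1$, so $x_k$
is a generator.
\end{proof}

\section{The EHP sequences}\label{sec:EHP}

For $n\geq2$ there is a fiber sequence
$A_n\to\Omega T^n\to\Omega A_{2n}$, and hence an exact sequence
\begin{equation}\label{eq:EHP}
\cdots\to\varpi_{a-1}A_n\xrightarrow{E}\varpi_aT^n\xrightarrow{H}
\varpi_aA_{2n}\xrightarrow{P}\varpi_{a-2}A_n\to\cdots.
\end{equation}
For $n\geq3$ this is the main theorem of \cite{WW}. For $n=2$, we use the Hopf
fibration $A_4\to T^2\to BSL_2$ of the group $SL_2\simeq A_2$. It splits after
looping, so $\Omega T^2\simeq A_2\times\Omega A_4$. In this case we define $H$
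to be the projection, and $P=0$. In all cases,
$|H|\colon\Omega S^{2n}\to\Omega S^{4n-1}$ is onto in mod $2$ homology, because
the homology of its fiber $S^{2n-1}$ injects into that of $\Omega S^{2n}$.

The pair $(L_n,T^n)$ gives a second exact sequence
\begin{equation}\label{eq:EHP2}
\cdots\to\varpi_aT^n\xrightarrow{E'}\varpi_aA_{n+1}\xrightarrow{H'}
\varpi_a(L_n,T^n)\xrightarrow{P'}\varpi_{a-1}T^n\to\cdots,
\end{equation}
in which $E'$ is suspension by $\Gm$. Both sequences also exist before $\eta$
is inverted. They imply the following case of the Freudenthal theorem of
\cite{ABH}.

\begin{lemma}\label{lem:Freud}
For $m\geq2$, the relative homotopy sheaves of $T^m\to QT^m$ vanish below
degree $2m$.
\end{lemma}

\begin{proof}
This holds for $T^m\to L_m$ by Proposition \ref{prop:cells}, and for
$L_m\to\Omega^{1+\al}T^{m+1}$ by the fiber sequence underlying \eqref{eq:EHP}.
Now iterate.
\end{proof}

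Fix $n\geq2$. Write $L(j)$ for $L_n^{[2^{j+1}-1]}$, so that $L(0)=T^n$.

\begin{prop}\label{prop:fibration}
For $j\geq1$ there is a fiber sequence
\[
L(j-1)\to L(j)\xrightarrow{q_j}T^{2^jn},
\]
and the stabilization of $q_j$ is the restriction of $e_{2^j}$.
\end{prop}

\begin{proof}
Put $k=2^j$, $m=kn$, $Y=L(j-1)$, and $Z=L(j)$. The cells $T^i$ of $Z$ have
$i\leq2m-2$, so Lemma \ref{lem:Freud} lifts $e_k|Z$ to a map
$q_j\colon Z\to T^m$. Let $\Phi$ be its fiber. The cells $T^i$ of $Y$ have
$i<m$, so $Y\to Z$ lifts to $\Phi$. Both $Y$ and $\Phi$ are simply connected.
By (F2), it suffices to show that $C=\Sigma^\infty(\Phi/Y)$ is zero.

In the notation of Proposition \ref{prop:Hopf}, $x_kx_i$ is an odd multiple of
$x_{k+i}$ for $i<k$. So $H^*(|Z|;\F_2)$ is free over $H^*(S^{2m};\F_2)$, with
quotient $H^*(|Y|;\F_2)$. Lemma \ref{lem:Betti} and the Eilenberg-Moore
spectral sequence show that $|C|=0$.

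By (F5), there is a cofiber sequence of $S^1$-spectra
\[
C\to Z/Y\xrightarrow{\phi}T^m\wedge\Phi_+.
\]
Hence $C$ is $(m-1)$-connective, and $T^m\wedge C$ is $(2m-1)$-connective. It
follows that $[Z/Y,T^m\wedge C]=0$, so $\phi$ lifts to a map
$\psi\colon Z/Y\to T^m\wedge Y_+$. Since $|C|=0$, the map $|\psi|$ is an
equivalence. By Lemma \ref{lem:even}, so is $\psi$. Taking the cofiber of
$\phi$, we find that $\Sigma C\simeq T^m\wedge C$. Since $m>1$, this forces $C$
to be infinitely connective.
\end{proof}

Filtering $L_n$ by the $L(j)$ gives a spectral sequence
\begin{equation}\label{eq:SS}
\bigoplus_{j\geq1}\varpi_aT^{2^jn}\Rightarrow\varpi_a(L_n,T^n),
\end{equation}
with finitely many non-zero terms in each degree. Let $q_0$ be the identity.
For $j\geq0$ and $m=2^jn$, let $\delta_j$ be the composite
\[
\pi_{a+b\al}T^{2m}\cong\pi_{a+b\al}(L(j+1),L(j))\to\pi_{a-1+b\al}L(j)
\xrightarrow{q_j}\pi_{a-1+b\al}T^m.
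\]
The maps $\delta_j$ with $j\geq1$ form the first differential of \eqref{eq:SS}.
The map $\delta_0$ is the edge map $\varpi_aT^{2n}\to\varpi_a(L_n,T^n)$
followed by $P'$.

\section{Classical Hopf invariants}

This section concerns ordinary $2$-local homotopy theory. Its contents belong
to the classical EHP calculus \cite{To,Wh}, but we prove them in the form that
we need.

Suppose that $x\in\pi_{i+1}S^{r+1}=\pi_i\Omega S^{r+1}$ lifts to the stage
$J_kS^r$ of the James construction. This is automatic when $i<(k+1)r$.
Collapsing to the top cell gives a stable class $h_k(x)$ in the $(i-kr)$-stem.
Any stable map $\Omega S^{r+1}\to S^{kr}$ is null on $J_{k-1}S^r$. So if it has
odd degree on $H_{kr}$, then it takes $x$ to a unit multiple of $h_k(x)$. The
James-Hopf invariant is one such map. It follows that $h_k(x)$ does not depend
on the lift, and that up to a unit it is unchanged by self-equivalences of
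$\Omega S^{r+1}$.

The groups $\pi_7S^3$ and $\pi_8S^3$ are generated by $\nu'\eta$ and
$\nu'\eta^2$ \cite{To}. Since $\nu'$ lifts to $J_2S^2$, the invariant $h_2$ is
defined on these groups too.

\begin{lemma}\label{lem:top1}
Let $n\geq 2$ be even. Suppose that $v\in\pi_{4n}S^{2n}$ and
$u\in\pi_{4n-1}S^{2n-1}$ satisfy $Ev=[\iota,\iota]$ and $Eu=[\iota,\iota]\eta$.
Then
\[
h_2(v)=\eta,\qquad h_2(\eta\circ v)=\eta^3,\qquad h_2(u)=\eta^2.
\]
\end{lemma}

\begin{proof}
Let $\chi\in\pi_{2n}U(n)$ classify the bundle $U(n+1)\to S^{2n+1}$. Its image
in $\pi_{2n}SO(2n+1)$ classifies the tangent bundle, so $J(\chi)$ suspends to
the Whitehead square. The Hopf invariant of $J(\chi)$ is a suspension of the
projection of $\chi$ to $S^{2n-1}$ \cite{Wh}, which is $\eta$ because $n$ is
even. The class $v$ differs from $J(\chi)$ by a multiple of
$[\iota,\iota]\eta$, whose Hopf invariant is $2\eta=0$. So $h_2(v)=\eta$.

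The map $\eta\colon S^{2n}\to S^{2n-1}$ is a suspension, so
$h_2(\eta\circ v)=\eta^2h_2(v)$ by \cite[Proposition 2.2]{To}. Next,
\[
E(\eta\circ v)=[\eta,\eta]=[\iota,\iota]\eta^2=E(u\eta).
\]
Thus $\eta\circ v$ and $u\eta$ differ by a multiple of
$[\iota_{2n-1},\iota_{2n-1}]\nu$, whose Hopf invariant is zero. Hence
$h_2(u)\eta=\eta^3\neq0$, and $h_2(u)=\eta^2$.
\end{proof}

By Lemma \ref{lem:Betti}, the maps $\delta_j$ realize to maps
$\delta\colon\pi_iS^{4m}\to\pi_{i-1}S^{2m}$, where $m=2^jn\geq2$.

\begin{lemma}\label{lem:top2}
The invariant $h_2(\delta\iota)$ is twice a unit. If $x\in\pi_{8m}S^{4m}$ has
$h_2(x)=\eta$, then $h_4(\delta x)=\eta^2$.
\end{lemma}

\begin{proof}
The spaces $|L(j)|$ are skeleta of $\Omega S^{2n+1}$, so we may identify them
with stages of the James construction. The maps $|q_j|$ serve only to identify
the fibers of the inclusions with loop spaces of spheres, and the statement is
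independent of those identifications. We may therefore use iterated James-Hopf
maps instead. Then $\delta$ becomes the boundary map of the fibration
$S^{2m}\to J_3S^{2m}\to S^{4m}$, which is $PE$. In particular,
$\delta\iota=\pm[\iota,\iota]$ has Hopf invariant $\pm2$.

For the second claim, consider the fibration
\[
Y=\Omega S^{2m}\to X=\Omega^2S^{2m+1}\to Z=\Omega^2S^{4m+1}.
\]
Let $\xi\in\pi_{8m-1}(X,Y)\cong\pi_{8m-1}Z$ correspond to $Ex$. Its boundary is
$\delta x$. By \cite{CLM}, $H_*(X;\F_2)=\F_2[y_0,y_1,\dots]$, where $y_i$ has
degree $2^{i+1}m-1$ and $Sq^1_*y_{i+1}=y_i^2$. The homology of $Y$ is
$\F_2[y_0]$, and $y_1$ maps to the bottom class of $Z$.

The Snaith splitting of $X$ is compatible with the James splitting of $Y$
\cite{CMT}. So $X/Y$ is stably a wedge of spectra $D_i$ for $i\geq2$. The cells
of $D_i$ are the monomials of weight $i$ other than $y_0^i$, where $y_l$ has
weight $2^l$. Let $\xi_i$ be the component of $\xi$ in $D_i$. Then
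$h_4(\delta x)$ is the image of $\xi_4$ under the map
$\gamma\colon D_4\to\Sigma S^{8m-4}$ that records the attaching maps to the
cell $y_0^4$.

The cells $y_0^2y_1$, $y_1^2$, and $y_2$ of $D_4$ have dimensions $8m-3$,
$8m-2$, and $8m-1$. The first attaches to $y_0^4$ with degree twice a unit, and
the third attaches to the second in the same way. The square of the cellular
boundary is zero, so the second attaches trivially to the first. Therefore
$\pi_{8m-1}D_4$ is generated by $\eta^2[y_0^2y_1]$ and $\eta[y_1^2]$. The map
$\gamma$ takes the first of these to $2\eta^2=0$. It takes the second to
$\eta^2$, since
\[
Sq^2_*(y_1^2)=(Sq^1_*y_1)^2=y_0^4.
\]

It remains to see that $\xi_4$ involves the second generator. Map $X/Y$ to the
weight two summand $M=S^{8m-2}\cup_2e^{8m-1}$ of $Z$. The image of $\xi$ is
$h_2(x)=\eta$ on the bottom cell, which is non-zero. The spectra $D_2$ and
$D_3$ have dimension at most $6m-2$, so they map trivially to $M$. For
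$i\geq5$, the cells of $D_i$ have dimension at least $10m-4\geq8m$, so
$\xi_i=0$. Finally, $\eta^2[y_0^2y_1]$ maps to zero in $M$ by connectivity.
\end{proof}

\section{Generators and operations}

We now define the unstable generators. In this definition and the next lemma,
the base field is $\Q$ and $\eta$ is not inverted.

\begin{defn}\label{defn:gen}
For $n\geq3$, let $w_n=P\iota\in\pi_{2n-3+2n\al}A_n$. For even $n\geq2$, choose
$v_n\in\pi_{2n-1+(2n+1)\al}T^n$ with $E'v_n=w_{n+1}$. For $n\geq2$, let
\[
\omega_n=\delta_0\iota\in\pi_{2n-1+2n\al}T^n,\qquad
z_n=\delta_0v_{2n}\in\pi_{4n-2+(4n+1)\al}T^n.
\]
\end{defn}

Proposition \ref{prop:fibration} shows that $E'$ is onto in degree $2n-1$, with
kernel $\omega_n\KMW_*$. In particular $v_n$ exists. By Lemma \ref{lem:Betti},
$|w_n|$ and $|\omega_n|$ generate the first non-zero kernels of suspension, so
they are unit multiples of Whitehead squares.

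Let $n$ be even. By Lemmas \ref{lem:top1} and \ref{lem:unit}, the element
$Hv_n$ of $\KMW_{-1}$ is a unit multiple of $\eta$. The element $H\omega_n$ of
$\KMW_0$ has even rank, and $\eta$ kills the hyperbolic plane. So there is an
element $c$ of $\KMW_0$ of rank zero such that $H(\omega_n\eta-v_nc)=0$. Choose
$u_n\in\pi_{2n-2+(2n+1)\al}A_n$ with
\begin{equation}\label{eq:u}
Eu_n=\omega_n\eta-v_nc.
\end{equation}
Then $E|u_n|=[\iota,\iota]\eta$.

For $n\geq2$, the map $e_2\colon L_{n-1}\to QT^{2n-2}$ induces a homomorphism
\[
e_2\colon\varpi_aA_n\to\Pi_{a-2n+2}.
\]
The restriction of $e_2$ to $T^{n-1}$ is null by connectivity, so this
homomorphism factors through $H'$ when $n\geq3$.

\begin{lemma}\label{lem:gen}
\mbox{}
\begin{enumerate}
\item For even $n$, the elements $Hv_n$ and $e_2u_n$ represent units of $W$.
\item For $j\geq0$ and $m=2^jn$, the element $e_2H\delta_jv_{2m}$ represents a
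unit of $W$. In particular, so does $e_2Hz_n$.
\item For $j\geq1$ and $m=2^jn$, we have $\delta_j\iota=\omega_mc_0+v_mc_1$,
where $c_i\in\KMW_i$ and $c_0$ is a unit.
\end{enumerate}
\end{lemma}

\begin{proof}
We have already treated $Hv_n$. The element $e_2u_n$ lies in $\KMW_{-2}$. By
Proposition \ref{prop:Hopf} and Lemma \ref{lem:top1}, it realizes to
$h_2|u_n|=\eta^2$. Now Lemma \ref{lem:unit} gives (1).

The element in (2) also lies in $\KMW_{-2}$. The stable map
$|e_2|\circ|H|\colon\Omega S^{2m}\to S^{8m-4}$ has odd degree, so this element
realizes to $h_4(\delta|v_{2m}|)$. That is $\eta^2$ by Lemmas \ref{lem:top1}
and \ref{lem:top2}.

For (3), the class $\delta_j\iota$ is the image under $q_j$ of a class that
dies in $L_n$. Since $q_j$ extends stably over $L_n$, it is stably zero. Lemma
\ref{lem:Freud} for $T^{m+1}$ shows that $EE'\delta_j\iota=0$. Thus
$E'\delta_j\iota=w_{m+1}c_1$ for some $c_1\in\KMW_1$, and then
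$\delta_j\iota-v_mc_1=\omega_mc_0$ for some $c_0\in\KMW_0$. The realization of
$c_1$ is a map $S^{4m-1}\to S^{4m}$, so it is null. Comparing Hopf invariants
by Lemma \ref{lem:top2}, we see that $c_0$ has odd rank.
\end{proof}

Now return to the field $F$. The stable stems do not act on unstable homotopy
groups a priori, so we use a substitute. Let $R_0=W$. For $s\geq1$, let $R_s$
be the image of the suspension map
\[
\varpi_{s+1}A_2\to\varpi_{s+3}T^3.
\]

\begin{lemma}\label{lem:R}
Composition makes $R$ a graded ring, and stabilization $R\to\Pi$ is a ring map.
The groups $\varpi_aX$ for $a\geq3$ form a natural right $R$-module, as do the
groups $\varpi_aA_2$ for $a\geq2$. Suspensions, boundary maps, $H$, and the
$e_k$ are $R$-linear on these groups.
\end{lemma}

\begin{proof}
Represent an element of $R_s$ by a map $\theta$ from a sphere to $A_2$, and an
element of $\varpi_aX$ by $x\colon S^{a+b\al}\to X$ with $b\geq3$. Write
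$S^{a+b\al}=A_2\wedge S$, and define $x\theta=x\circ(\theta\wedge S)$. The
sphere $S$ is a suspension of $S^{2+\al}$. By (F1), every element $c$ of
$\KMW_{\leq0}$, including $\eta$, can be represented on this factor. Since
\[
(1\wedge c)(\theta\wedge1)=(\theta\wedge1)(1\wedge c),
\]
the product passes to the colimits and commutes with $W$. It is additive in $x$
because $\theta\wedge S$ is a suspension, and it depends only on the image of
$\theta$ in $\varpi_*T^3$. A composite of suspensions of maps to $A_2$ is again
such a suspension, so $R$ is a ring.

The maps listed are all induced by maps of loop spaces, so they commute with
precomposition by suspensions. Finally, $E$ identifies $\varpi_aA_2$ with the
kernel of $H$ on $\varpi_{a+1}T^2$, which is a submodule.
\end{proof}

\section{Unstable $\eta$-inverted homotopy groups}

Consider the spheres
\begin{equation}\label{eq:list}
A_2,\ T^2,\ A_3,\ T^3,\ A_4,\ \dots,
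\end{equation}
each of which is a suspension of the previous one. For $X$ in this list, let
$U(X)$ be the free graded $R$-module on the generators in Table \ref{tbl:gen}.
There is an evident map $U(X)\to\varpi_*X$. By \eqref{eq:u}, we may use $Eu_n$
in place of $\omega_n$ as a basis element.

\begin{table}[ht]
\caption{Generators of $U(X)$}\label{tbl:gen}
\begin{tabular}{llll}
\hline
$X$ & generators & degrees & stems\\ \hline
$A_n$, $n$ even & $u_n$ & $2n-2$ & $n-1$\\
$T^n$, $n$ even & $\omega_n,\ v_n,\ z_n$ & $2n-1,\ 2n-1,\ 4n-2$
 & $n-1,\ n-1,\ 3n-2$\\
$A_n$, $n$ odd & $w_n$ & $2n-3$ & $n-2$\\
$T^n$, $n$ odd & $z_n$ & $4n-2$ & $3n-2$\\ \hline
\end{tabular}
\end{table}

\begin{thm}\label{thm:main}
The map $R\to\Pi$ is an isomorphism. For each sphere $X=S^{d+q\al}$ in
\eqref{eq:list} and each $a\geq2$, the sequence
\[
0\to U(X)_a\to\varpi_aX\to\Pi_{a-d}\to0
\]
is exact.
\end{thm}

\begin{proof}
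We prove both statements by induction on the stem $s$. For $s\leq0$ they follow
from (F1). Let $s\geq1$, and assume them in stems less than $s$. When
$d\geq3$, it follows that $\varpi_*X$ is free over $R$ in those stems, with
basis consisting of $\iota$ and the generators of $U(X)$.

\emph{Step 1: the error term of \eqref{eq:EHP}.}
The module $\varpi_*A_{2n}$ has basis $\{\iota,u_{2n}\}$ through degree
$s+2n-2$. The map $e_2$ kills the multiples of $\iota$. So Lemma \ref{lem:gen}
shows that $\{\iota,Hz_n\}$ is also a basis in this range, as is
$\{Hv_n,Hz_n\}$ when $n$ is even.

\emph{Step 2: the error term of \eqref{eq:EHP2}.}
Let $m=2^jn$ with $j\geq1$. The module $\varpi_*T^m$ has basis
$\{\iota,v_m,\omega_m,z_m\}$ through degree $s+m-1$. The map $e_2H$ is
$R$-linear, and it kills the first three basis elements for degree reasons. By
Lemma \ref{lem:gen}(2) and (3), another basis in this range is
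\[
\{\iota,\ v_m,\ \delta_j\iota,\ \delta_jv_{2m}\}.
\]
In \eqref{eq:SS}, the first differential therefore takes the first two basis
elements of each term to the last two of the preceding term, and it kills the
last two. The ranges include degree $s+n+1$ for $j=1$ and degree $s+n+2$ for
$j\geq2$. So on the second page, the terms with $j\geq2$ vanish through degree
$s+n+2$. Hence $\varpi_*(L_n,T^n)$ is free through degree $s+n+1$ on the images
$\bar\iota$ and $\bar v$ of $\iota$ and $v_{2n}$.

By definition, $P'\bar\iota=\omega_n$ and $P'\bar v=z_n$. If $n$ is odd, then
$H'u_{n+1}$ is a unit multiple of $\bar\iota$, because $e_2u_{n+1}$ is a unit
and $e_2$ factors through $H'$.

\emph{Step 3: comparison of exact sequences.}
Let $X$ and $X'$ be consecutive spheres in \eqref{eq:list}. Let $B$ be the
error term of the sequence that relates them, and let $\widetilde B$ be the
free $R$-module on the two elements shown in Table \ref{tbl:EHP}.

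\begin{table}[ht]
\caption{The EHP sequences on basis elements}\label{tbl:EHP}
\begin{tabular}{lllll}
\hline
$X,\ X'$ & $n$ & $U(X)$ & $U(X')$ & $\widetilde B$\\ \hline
$A_n,\ T^n$ & even & $u_n$ & $Eu_n,\ v_n,\ z_n$ & $Hv_n,\ Hz_n$\\
$T^n,\ A_{n+1}$ & even & $v_n,\ P'\bar\iota,\ P'\bar v$ & $E'v_n$
 & $\bar\iota,\ \bar v$\\
$A_n,\ T^n$ & odd & $P\iota$ & $z_n$ & $\iota,\ Hz_n$\\
$T^n,\ A_{n+1}$ & odd & $P'\bar v$ & $u_{n+1}$ & $H'u_{n+1},\ \bar v$\\ \hline
\end{tabular}
\end{table}

In each row, the basis elements fall into pairs consisting of an element and
its image. Send the first member of each pair to the second, and the second to
zero. This defines a long exact sequence of free modules that maps to
\eqref{eq:EHP} or \eqref{eq:EHP2}.

Write $G_t$, $G'_t$, $U_t$, $U'_t$ for the parts of $\varpi_*X$, $\varpi_*X'$,
$U(X)$, $U(X')$ in stem $t$. Write $B_t$ and $\widetilde B_t$ for the parts of
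$B$ and $\widetilde B$ in degree $t+n$. We have a diagram with exact rows
\[
\begin{CD}
\widetilde B_{s+1} @>>> U_s @>>> U'_s @>>> \widetilde B_s @>>> U_{s-1}\\
@VVV @VVV @VVV @VVV @VVV\\
B_{s+1} @>>> G_s @>>> G'_s @>>> B_s @>>> G_{s-1}.
\end{CD}
\]
When $X=A_2$, the map $P$ is zero in both rows, and we replace the outer
columns by zero. Then in all cases the first and fourth vertical maps are
isomorphisms by Steps 1 and 2, and the fifth is injective by induction. A
diagram chase gives two conclusions. If $U_s\to G_s$ is injective, then so is
$U'_s\to G'_s$. Also, suspension induces an isomorphism between the cokernels
of these two maps.

For $X=A_2$, the map $U_s\to G_s$ is injective, since
$e_2(u_2\theta)=e_2(u_2)\theta$ and $R_{s-1}\cong\Pi_{s-1}$. So it is injective
for every $X$. Far along the list, $U_s$ is zero, and the colimit of the groups
$G_s$ is $\Pi_s$. So every cokernel maps isomorphically to $\Pi_s$. This proves
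exactness in stem $s$.

In particular, $\varpi_{s+1}A_2\to\Pi_s$ is onto, with kernel $u_2R_{s-1}$. By
\eqref{eq:u}, $E'Eu_2$ is a multiple of $w_3$, so $u_2$ dies in $T^3$. Hence
$R_s\cong\Pi_s$.
\end{proof}

\begin{cor}\label{cor:even}
For even $n\geq2$ and $a\geq2$, the map
\[
(e_1,e_2)\colon\varpi_aA_n\to\Pi_{a-n+1}\oplus\Pi_{a-2n+2}
\]
is an isomorphism.
\end{cor}

\begin{proof}
The kernel of $e_1$ is free on $u_n$, and $e_2u_n$ is a unit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:spheres}]
For $s\geq1$, Corollary \ref{cor:even} provides a section
$\sigma\colon\Pi_s\to\varpi_{s+1}A_2$ of stabilization. Its suspensions split
the sequences of Theorem \ref{thm:main} in positive stems, and there is nothing
to split in stem $0$. The degrees are read from Table \ref{tbl:gen}. The
remaining sphere is $\bP^1$, and $\eta\colon A_2\to\bP^1$ is an isomorphism on
$\varpi_a$ by (F4).
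\end{proof}

\begin{eg}
Let $F=\R$. By \eqref{eq:stable}, $\varpi_2SL_2=\Z_{(2)}$. For $k\geq1$, the
groups $\varpi_{4k}SL_2$ and $\varpi_{4k+1}SL_2$ are both $\Z_{(2)}/8k$. All
other higher groups vanish. So the image of $J$ pattern of \cite{GI} occurs
twice. The first copy is stable, and the second dies in $(\bP^1)^{\wedge3}$.
\end{eg}

\section{Special linear groups}

\begin{prop}\label{prop:Stiefel}
Let $n\geq2$ be even. Then $\varpi_a(SL_{n+1}/SL_{n-1})=0$ for all $a\geq2$.
\end{prop}

\begin{proof}
Let $\partial$ be the boundary map of the fiber sequence
$A_n\to SL_{n+1}/SL_{n-1}\to A_{n+1}$. Since $n$ is even, $\partial\iota$
realizes to $\eta$. So $e_1\partial\iota$ is a unit by Lemma \ref{lem:unit},
while $e_2\partial\iota=0$ for degree reasons. The class $\partial w_{n+1}$
realizes to $\partial E|v_n|=\eta\circ|v_n|$. By Lemma \ref{lem:top1}, the
element $e_2\partial w_{n+1}$ of $\KMW_{-3}$ realizes to $\eta^3$, so it too
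represents a unit.

Let $a\geq2$. By Theorem \ref{thm:main}, every element of $\varpi_{a+1}A_{n+1}$
is uniquely of the form $\tilde\theta+w_{n+1}\theta'$, where
$\theta\in\Pi_{a-n+1}$ and $\theta'\in\Pi_{a-2n+2}$. Here $\tilde\theta$ is the
suspension of $\sigma(\theta)$, or $\iota\theta$ in stem $0$. It is a
$T^1$-suspension, so $\partial\tilde\theta$ is the composite of $\partial\iota$
with a $\Gm$-suspension that stabilizes to $\theta$. Thus
\[
e_1\partial\tilde\theta=(e_1\partial\iota)\theta,\qquad
e_2\partial\tilde\theta=0,\qquad
e_2\partial(w_{n+1}\theta')=(e_2\partial w_{n+1})\theta'.
\]
So $(e_1,e_2)\partial$ is triangular with units on the diagonal. By Corollary
\ref{cor:even}, $\partial\colon\varpi_{a+1}A_{n+1}\to\varpi_aA_n$ is an
isomorphism.

When $n=2$, we also need that $\partial$ is injective on $\pi_{2+b\al}A_3=W$
for $b\geq4$. This holds because $e_1\partial\iota$ is a unit.
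\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:SL}]
For odd $n$, use Proposition \ref{prop:Stiefel} and induction, starting from
$SL_1$. For even $n$, the vanishing for $SL_{n+1}$ shows that the boundary map
$\varpi_{a+1}A_{n+1}\to\varpi_aSL_n$ is an isomorphism. Its composite with the
projection to $\varpi_aA_n$ is the isomorphism $\partial$.
\end{proof}

\section{The range of $\eta$-periodicity}

Ormsby, R\"ondigs, and {\O}stv{\ae}r \cite[Theorem 5.5]{ORO} show that the
stable stem in degree $s+t\al$ agrees with its $\eta$-localization when
$2t>\max(3s+5,4s)$. In particular, this holds when $s\geq0$ and $t\geq2s+3$.
The EHP sequences carry this range over to the unstable groups.

\begin{proof}[Proof of Theorem \ref{thm:range}]
For $a\geq2$ and $b\geq1$, let $M_{a,b}$ be the cofiber of
$\eta\colon S^{a-1+(b+1)\al}\to S^{a-1+b\al}$. The set $[M_{a,b},X]$ is trivial
exactly when $\eta\colon\pi_{a+b\al}X\to\pi_{a+(b+1)\al}X$ is onto and $\eta$
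is injective on $\pi_{a-1+b\al}X$. So it suffices to show that $[M_{a,b},X]$ is
trivial for $b\geq2a+4$.

Define
\[
c(T^2)=2,\quad c(A_3)=3,\quad c(T^n)=3-n\ \ (n\geq3),\quad
c(A_n)=5-n\ \ (n\geq4).
\]
We claim that for these spheres $[M_{a,b},X]$ is trivial when $b\geq2a+c(X)$.
We induct on the stem of $\varpi_aX$. In negative stems the claim follows from
connectivity. In a fixed stem, it holds for $T^n$ with $n$ large, by Lemma
\ref{lem:Freud} and the stable result. Now descend along \eqref{eq:list}.

For $n\geq3$, the set $[M_{a,b},A_n]$ is trivial if both $[M_{a+1,b},T^n]$ and
$[M_{a+2,b},A_{2n}]$ are. The last of these is in a lower stem, and
\[
c(A_n)\geq\max\bigl(c(T^n)+2,\ c(A_{2n})+4\bigr).
\]
For $n\geq2$, Proposition \ref{prop:fibration} shows that $[M_{a,b},T^n]$ is
trivial if $[M_{a,b+1},A_{n+1}]$ and all $[M_{a+1,b},T^{2^jn}]$ with $j\geq1$
are. The latter are in lower stems, and
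\[
c(T^n)\geq\max\bigl(c(A_{n+1})-1,\ c(T^{2^jn})+2\bigr).
\]
This proves the claim.

We localize $SL_n$ by localizing $BSL_n$ and looping. Then $A_2\simeq SL_2$ is
a retract of $\Omega T^2$, so $[M_{a,b},SL_2]$ is trivial for $b\geq2a+4$. The
fiber sequences $SL_{n-1}\to SL_n\to A_n$ give the same for all $SL_n$.
Finally, $\bP^1$ and $A_2$ have the same groups $\pi_{a+b\al}$ for $a\geq2$.
\end{proof}

\end{document}
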